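# The all-order expansion of the number of lozenge tilings of a polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eynard wrote the number of lozenge tilings of a polygon as a matrix integral. He conjectured that its logarithm has a complete large-size expansion, given by topological recursion on the limit-shape curve. We prove such an expansion for generic simply connected Kenyon–Okounkov polygons with any number of sides, up to an additive affine function of the side positions. In particular, for $3d$ sides and size $T$ the number of tilings contains the universal factor $T^{-(d-1)/12}$. The two coordinates of the curve must be exchanged in the conjecture, which otherwise fails for hexagons. The proof rests on exact bilinear equations in the side positions, one of which is an elliptic difference equation.

## 1. Introduction

### 1.1 Previous results

The main theorem of Eynard [E, Theorem 3.1] expresses the number $Z$ of tilings as a chain-of-matrices integral. Its purpose is to expand $\log Z$ to all orders. In [E] the existence of an expansion is assumed, and the resulting formula is left as Conjecture 6.1. The best rigorous results I know are the following.

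* Cohn, Kenyon and Propp [CKP] found $\log Z$ up to $o(T^2)$ for general domains of size $T$. Kenyon and Okounkov [KO] solved their variational problem for polygons by a rational curve.
* Product formulas, such as MacMahon's, give all orders for special domains (see [G]).
* Borot, Gorin and Guionnet [BGG] obtained finite-size expansions for off-critical discrete $\beta$-ensembles. These apply to domains glued from trapezoids along one common line, including domains that are not simply connected.
* Huang [Hu] proved Gaussian free field fluctuations for simply connected polygons with $3d$ sides.

A general polygon has no product formula and is not such a gluing. To my knowledge, no term of $\log Z$ beyond the first was known for it. We obtain an expansion to all orders and identify its coefficients.

### 1.2 Polygons

The lines $X_a\in\mathbb Z$ cut the plane $X_1+X_2+X_3=0$ into the triangular lattice. Fix $d\ge2$ and $m=3d$. Indices $i$ are taken modulo $m$. The *colour* $c(i)\in\{1,2,3\}$ is $i$ modulo 3, and $I_a$ is the set of indices of colour $a$. Write $e_I=\sum_{i\in I}e_i$.

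A vector $\nu\in\mathbb R^m$ defines a closed polygonal line whose $i$-th side lies on $X_{c(i)}=\nu_i$. This side has signed length
$$s_i=\nu_{i-1}+\nu_i+\nu_{i+1}.$$
Call $\nu$ *admissible* if the line bounds a simple polygon $\Omega(\nu)$ that lies, along side $i$, in $X_{c(i)}\ge\nu_i$ when $s_i>0$ and in $X_{c(i)}\le \nu_i$ when $s_i<0$. We allow $s_i=0$ if $s_{i-1}s_{i+1}<0$. The angles are then $120^\circ$ or $300^\circ$, or $240^\circ$ at a side of length zero. Admissible vectors form an open cone.

Let $V=\{\sum\nu_i=0\}$, which is the condition that the boundary height function closes up, and let $\Lambda=V\cap\mathbb Z^m$. For admissible $n\in\Lambda$, let $Z(n)$ be the number of lozenge tilings of $\Omega(n)$.

### 1.3 The spectral curve

*Kenyon–Okounkov data* for an admissible $\nu\in V$ are points $p_1<\dots<p_m$ and a real rational function $y(z)$ of degree $d$, up to real Möbius changes of $z$, with three properties.

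* **(K1)** $y(p_i)=0,1,\infty$ for $c(i)=1,2,3$ respectively.
* **(K2)** Write $\omega=\sum_i\frac{\nu_i\,dz}{z-p_i}=h\,dz=\eta\,dy$. At every zero of $dy$, the function $\eta$ is holomorphic and $d\eta\ne0$.
* **(K3)** For $\operatorname{Im}z>0$ let $X(z)$ be the real solution of $\eta=\frac{X_1}{y}+\frac{X_2}{y-1}$. Then $X$ is a diffeomorphism onto the liquid region of the limit shape of $\Omega(\nu)$. The lozenge densities at $X(z)$ are the angles of the triangle $(0,1,y(z))$ divided by $\pi$.

By (K1), the zeros and poles of $y$ interlace. So $y$ preserves the upper half-plane, $y'>0$ on $\mathbb R$, and the $2d-2$ zeros $r$ of $dy$ are not real.

A *regular cone* is an open convex cone $U\subset V$ of admissible vectors on which such data exist and vary continuously, with the zeros $r$ simple.

Kenyon and Okounkov construct these data for generic feasible polygons, by continuous deformation [KO, Theorem 2, §1.8, §3]. Here *feasible* means that the boundary spans a limit of stepped surfaces. The variable $z$ parametrizes the tangent lines of the frozen boundary, and $d\eta\neq0$ holds because their curve has smooth branches. Data with a multiple zero of $dy$ form a set of dimension less than $\dim V$. Thus **a generic feasible admissible polygon lies in a regular cone**.

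Put $\omega_{0,1}=\omega$ and $\omega_{0,2}=dz_1dz_2/(z_1-z_2)^2$. Let $\sigma$ be the local involution of $y$ at $r$. The topological recursion [EO] is
$$\omega_{g,k+1}(z_0,J)=\sum_r\operatorname*{Res}_{z=r}\frac{\int_{\sigma z}^z\omega_{0,2}(z_0,\cdot)}{2(\omega(z)-\omega(\sigma z))}\Big[\omega_{g-1,k+2}(z,\sigma z,J)+{\sum}'\omega_{g_1,|J_1|+1}(z,J_1)\,\omega_{g_2,|J_2|+1}(\sigma z,J_2)\Big].$$
The primed sum is over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting terms that contain $\omega_{0,1}$.

For $\delta\in V$ and rational $f$, put $\int_\delta df=\sum_i\delta_if(p_i)$. Let $\zeta_i=y,\ y-1,\ 1/y$ for $c(i)=1,2,3$, and set
$$Q_{ij}=\log|p_i-p_j|\quad(i\ne j),\qquad Q_{ii}=-\log|\zeta_i'(p_i)|.$$
We regard $Q$ as a bilinear form on $V$; as such it is Möbius invariant. The free energies are
$$F_0=\tfrac12Q(\nu,\nu),\qquad \partial_\delta F_1=\int_\delta\omega_{1,1},\qquad F_g=\frac1{2-2g}\sum_r\operatorname*{Res}_{r}\Phi\,\omega_{g,1}\quad(g\ge2),$$
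where $\Phi=\sum\nu_i\log(z-p_i)$. The function $F_1$ is defined up to a constant.

### 1.4 Results

**Theorem 1.** *Let $U$ be a regular cone. There are a linear form $\ell$ and a constant $c$ with the following property. For every $G\ge1$ and every closed cone $K\subset U\cup\{0\}$,*
$$\log Z(n)=\sum_{g=0}^GF_g(n)+\ell(n)+c+O(|n|^{-2G}),\qquad n\in K\cap\Lambda,\quad |n|\to\infty .$$
*Equivalently, locally uniformly in $\nu\in U$ with $T\nu\in\Lambda$,*
$$\log Z(T\nu)\sim T^2F_0(\nu)+T\ell(\nu)-\frac{d-1}{12}\log T+F_1(\nu)+c+\sum_{g\ge2}T^{2-2g}F_g(\nu).$$

I do not compute $\ell$ and $c$, which depend only on $U$. For hexagons $\ell=0$ by MacMahon's formula, and I expect this in general. Both cancel from ratios such as $Z(n+\delta)Z(n-\delta)/Z(n)^2$. Domains with holes and the $q$-weighted Conjecture 6.2 of [E] are not treated.

The exact input is the following system. Let $\epsilon_{ijk}=1$ if $i,j,k$ are in cyclic order, and $\epsilon_{ijk}=-1$ otherwise.

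**Theorem 2.** *Let $K$ be a closed cone whose nonzero elements are admissible. The following hold for all large $n\in K\cap\Lambda$.*

**(I)** *$Z(n+t)=Z(n)$ for the translations $t=e_{I_a}-e_{I_b}$.*

**(H)** *For $i<j<k<l$, with $Z_{uv}=Z(n-e_i-e_k+e_u+e_v)$,*
$$Z_{ik}Z_{jl}=Z_{ij}Z_{kl}+Z_{il}Z_{jk}.$$

**(E)** *For every $i$ and every colour $b\ne c(i)$,*
$$\sum_{j\in I_b}Z(n+e_i-e_j)\,Z(n-e_i+e_j)=Z(n)^2 .$$

**(S)** *For $j\in I_2$ and $k\in I_3$,*
$$\sum_{i\in I_1}\epsilon_{ijk}\,(n_i+n_j+n_k)\,Z(n+e_j-e_i)\,Z(n+e_i-e_k)=0 .$$

Identity (I) is obvious, and (H) is a form of Kuo's condensation [Ku]. The idea that moving the sides generates an integrable system is Okounkov's [O].

Section 2 proves Theorem 2. Section 3 shows that $\exp\sum F_g$ solves the same system formally. Sections 4 and 5 use the ellipticity of (E) to show that the second differences of $\log Z$ converge to those of $F_0$. Section 6 shows that the linearized system is rigid, which gives all orders. Section 7 compares Theorem 1 with the wording of [E].

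## 2. Proof of Theorem 2

A family $(\Delta_I)_{|I|=u}$ satisfies the *Plücker relations* if, whenever $|S|=u+1$ and $|S'|=u-1$,
$$\sum_{x\in S\setminus S'}(-1)^{\text{position of }x\text{ in }S\triangle S'}\,\Delta_{S\setminus x}\,\Delta_{S'\cup x}=0. \tag{1}$$

We use the following theorem of Kuo and Postnikov, in the form of [L, §4]. Take an edge-weighted bipartite graph in a disc, with boundary vertices $1,\dots,m$ of degree one in cyclic order. To a matching covering all interior vertices, assign the set $I$ of used black and unused white boundary vertices. Then the total weights $\Delta_I$ satisfy (1).

A *row* of colour $a$ and level $k$ is the strip $k\le X_a\le k+1$. Each lozenge is the intersection of a row of some colour $a$ with a row of colour $a+1$. Give it weight $q^k$, where $k$ is the level of the first row. Let $Z_q$ be the weighted number of tilings, and put
$$\tau_q(n)=q^{C(n)}Z_q(n),\qquad C(n)=\sum_i\binom{n_i}2n_{i+1}.$$

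**Lemma 3.** *Let $N\in\mathbb Z^m$ be at bounded distance from a large point of $K$. The numbers $\Delta_I=\tau_q(N+e_I)$, with $|I|=-\sum N_i$, satisfy (1).*

*Proof.* All points of the cube $N+\{0,1\}^m$ are admissible. Call side $i$ *short* if $|s_i(N)|\le20$, and *long* otherwise. No two short sides are adjacent.

Choose $n^*$ in the cube so that each side is of one of two kinds:

* *positive*: $n_i^*=N_i$ and $s_i(n^*)\ge0$;
* *negative*: $n^*_i=N_i+1$ and $s_i(n^*)\le0$.

For long sides the sign of $s_i(N)$ decides. For a short side, the two choices of $n_i^*$ then give consecutive values of $s_i$, so one of them works.

Switching $n_i^*$ to its other value moves side $i$ inward. This removes a trapezoid $\Gamma_i$ of height one, with bases $|s_i|$ and $|s_i|+1$. The $|s_i|$ triangles with an edge on side $i$ have no neighbours in the polygon outside $\Gamma_i$. So deleting one of the other $|s_i|+1$ triangles forces the tiling of the rest of $\Gamma_i$. Choose such a triangle $v_i$, in the middle of $\Gamma_i$ if the side is long.

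Now delete $v_i$ for all $i$ in a set $J$. Remove the forced lozenges one side at a time, treating short sides first. Earlier moves change a long trapezoid only at its ends, so the previous paragraph applies at each step. What remains is $\Omega(N+\delta)$, where $\delta_i=1_J(i)$ for positive sides and $\delta_i=1-1_J(i)$ for negative sides.

Consider the weight of the forced lozenges. If sides $i$ and $i+1$ both move, the first move changes the second trapezoid by one lozenge at its end. That lozenge lies in the rows of levels $N_i$ and $N_{i+1}$, so it has weight $q^{N_i}$. It is added if the two sides are of the same kind and removed otherwise. In all cases, the total forced weight is $q$ to the power
$$\sum_iN_i\delta_i\delta_{i+1}+(\text{affine in }\delta)=C(N+\delta)+(\text{affine in }\delta).$$

The triangles $v_i$ touch the boundary in cyclic order. They lie in one class of the bipartite dual graph for positive sides, and in the other class for negative sides. Attach a boundary vertex to each $v_i$ and apply the quoted theorem. Factors $q^{\text{affine in }\delta}$ do not affect (1). ∎

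**Lemma 4.** *With $\rho_a(n)=\sum_{i\in I_a}(3n_i^2+n_i)/2$,*
$$\tau_q(n+e_{I_a}-e_{I_{a+1}})=q^{\rho_{a+2}(n)-\rho_a(n)}\,\tau_q(n).$$

*Proof.* By cyclic symmetry take $a=1$. Let $L_{ab}$ count the lozenges of a tiling that lie in rows of colours $a$ and $b$. The translation multiplies the weight of the tiling by $q^{L_{12}-L_{23}}$.

These two kinds of lozenges form paths from the sides of colour 2 with $s_i>0$ to those with $s_i<0$. Along a path, $X_1-X_3$ increases by one across a lozenge of the first kind and decreases by one across the second kind. Its mean on side $i\in I_2$ is $n_{i-1}-n_{i+1}$. Hence
$$L_{12}-L_{23}=\sum_{I_2}s_i(n_{i+1}-n_{i-1})=\sum_{I_3}n_i^2-\sum_{I_1}n_i^2+\sum_{I_2}n_in_{i+1}-\sum_{I_1}n_in_{i+1}.$$
The change of $C$ is
$$\sum_{I_1}n_in_{i+1}-\sum_{I_2}n_in_{i+1}+\sum_{I_3}\binom{n_i+1}2-\sum_{I_1}\binom{n_i+1}2 .$$
Adding the two gives the claim. ∎

*Proof of Theorem 2.* Identity (H) is the three-term case of (1) at $q=1$.

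For (E), take $q=1$, $N=n-e_{I_b}$, $S=I_b\cup i$ and $S'=I_{c(i)}\setminus i$, and use (I). The colours alternate in $S\triangle S'$, so every term $j\in I_b$ has the sign opposite to that of the term $i$.

For (S), put
$$\Pi_i=\tau_q(n+e_j-e_i)\,\tau_q(n+e_i-e_k),\qquad \Pi=\tau_q(n)\,\tau_q(n+e_j-e_k).$$
First take $N=n-e_{I_2}-e_k$, $S=I_1\cup\{j,k\}$ and $S'=I_2$. The open cyclic interval from $i$ to $k$ contains an odd number of elements of $I_1\cup I_2$. It therefore contains an even number of elements of $S\triangle S'$ exactly when it contains $j$. Applying Lemma 4 to the first factors in (1) gives
$$\sum_{i\in I_1}\epsilon_{ijk}\,q^{3n_i+3n_k-2}\,\Pi_i=\Pi .$$
Next take $N=n-e_{I_1}$, $S=I_1\cup j$ and $S'=I_3\setminus k$. The same count on the interval from $j$ to $i$, and Lemma 4 applied to the second factors, give
$$\sum_{i\in I_1}\epsilon_{ijk}\,q^{-3n_j-2}\,\Pi_i=\Pi .$$
Subtract, divide by $q-1$ and let $q\to1$. ∎

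## 3. The formal solution

Fix a regular cone $U$.

**Lemma 5.** *Consider a first-order deformation $(\dot y,\dot p,\dot\nu)$, with $\dot\nu\in V$, that preserves (K1) and the conditions $h(r)=0$. The variation of $\Phi$ at fixed $y$ is $\sum\dot\nu_i\log(z-p_i)$ plus a constant. If $\dot\nu=0$, the deformation is an infinitesimal Möbius change of $z$.*

*Proof.* Put $w=-\dot y/y'$, so that $w(p_i)=\dot p_i$. The variation at fixed $y$ is
$$\dot\Phi+w\Phi'=\sum\dot\nu_i\log(z-p_i)+\Big[wh-\sum\frac{\nu_i\dot p_i}{z-p_i}\Big].$$
The bracket is regular at each $p_i$. It is regular at each $r$ because $h(r)=0$. It is regular at infinity because $w=O(z^2)$ and $h=O(z^{-2})$. So it is constant.

The variation of $\omega=\eta\,dy$ at fixed $y$ is also $\dot\eta\,dy-\dot y\,d\eta$, and $\dot\eta$ is regular at $r$. If $\dot\nu=0$ this form vanishes, so $\dot y(r)=0$ by (K2). Then $w\,\partial_z$ is a holomorphic vector field on the sphere. ∎

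Functions $y$ satisfying (K1), modulo Möbius maps, depend on $2d-2$ real parameters. The conditions $h(r)=0$ are $2d-2$ real equations. By Lemma 5 and the implicit function theorem, the data are real analytic on $U$ and constant along rays.

We use the following standard properties of the recursion [EO, BEO].

* **(a)** For $2g-2+k>0$, the form $\omega_{g,k}$ is symmetric and rational. It has poles only at the points $r$, has no residues, and is homogeneous of degree $2-2g-k$ in $\omega$. Its sum over a fibre of $y$, in any one variable, is zero.
* **(b)** For $g\ge1$, the following quadratic differential in $x$ is regular at the critical values of $y$:
$$\sum_{z\ne z'\in y^{-1}(x)}\Big[\omega_{g-1,2}(z,z')+\sum_{g_1+g_2=g}\omega_{g_1,1}(z)\,\omega_{g_2,1}(z')\Big].$$
* **(c)** If $\partial_\delta\omega=\int_\delta\omega_{0,2}$ at fixed $y$, then $\partial_\delta\omega_{g,k}=\int_\delta\omega_{g,k+1}$ at fixed $y$, and $\partial_\delta F_g=\int_\delta\omega_{g,1}$ for $g\ge1$.

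Lemma 5 verifies the hypothesis of (c). To treat $F_0$, note that
$$(Q\delta)_i=\lim_{z\to p_i}\Big(\sum_j\delta_j\log|z-p_j|-\delta_i\log|\zeta_i|\Big). \tag{2}$$
By Lemma 5, $\partial_\delta(Q\nu)_i=(Q\delta)_i+\text{const}$. Hence
$$\partial_\delta F_0=Q(\nu,\delta),\qquad \partial_\delta^2F_0=Q(\delta,\delta).$$
The last expression is $\int_\delta\int_\delta\omega_{0,2}$, regularized in the coordinates $\zeta_i$. So (c) gives $\partial_\delta^3F_0=\int_\delta\int_\delta\int_\delta\omega_{0,3}$.

For $\delta=e_{I_1}-e_{I_3}$ or $e_{I_2}-e_{I_3}$, the sum in (2) is $\log|y|$ or $\log|y-1|$ plus a constant. Therefore $Q(t,\cdot)=0$ on $V$ for every translation $t$.

For $g\neq1$, $F_g$ is homogeneous of degree $2-2g$. For $g=1$, the residue theorem gives $\partial_\nu F_1=\sum_r\operatorname{Res}_r\Phi\,\omega_{1,1}$. Write $y=y(r)+\zeta^2/2$ and $\eta=\eta(r)+\eta_1\zeta+\cdots$. The recursion gives $\omega_{1,1}=\big(-\frac1{8\eta_1\zeta^4}+O(\zeta^{-2})\big)d\zeta$, so each residue is $-1/24$. Thus
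$$F_1(T\nu)=F_1(\nu)-\frac{d-1}{12}\log T,$$
and the two forms of Theorem 1 agree.

For a divisor $D$ of degree zero, put
$$\Theta(D)=\exp\sum_{k\ge1,\ 2g-2+k>0}\frac{\hbar^{2g-2+k}}{k!}\int_D\!\cdots\!\int_D\omega_{g,k}.$$
Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin [ABDKS, Theorem 1.1] consider any rational spectral curve with simple ramification and $d\eta(r)\ne0$. They prove that the Taylor coefficients of the $\omega_{g,k}$ at a regular point generate a KP tau function. In the coordinate $z$, its value at the Miwa times of $D$ is $\Theta(D)$. Fay's identity for KP tau functions therefore reads, for $\deg D=-2$,
$$\sum_{\text{cyclic }(1,2,3)}(z_0-z_1)(z_2-z_3)\,\Theta(D+[z_0]+[z_1])\,\Theta(D+[z_2]+[z_3])=0. \tag{3}$$
Each coefficient in $\hbar$ is rational in the points, so (3) holds globally.

For $\delta\in\Lambda$ define
$$\tau(\delta)=e^{Q(\delta,\delta)/2}\;\Theta\Big(\sum\delta_i[p_i]\Big).$$
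By (c), $\log\tau(\delta)$ is the Taylor series of $\sum_g\hbar^{2g-2}F_g(\nu+\hbar\delta)$, up to terms affine in $\delta$.

**Proposition 6.** *With $n=\nu/\hbar$ and $Z(n+\delta)$ replaced by $\tau(\delta)$, the identities (I), (H), (E), (S) hold as formal series in $\hbar$.*

*Proof.* Identity (I) follows from $Q(t,\cdot)=0$ and the vanishing fibre sums in (a). Identity (H) is (3).

A nowhere vanishing family $(\Delta_I)$ that satisfies the three-term Plücker relations satisfies all of them. Indeed, the three-term relations determine it recursively from one $\Delta_{I_0}$ and the $\Delta_I$ with $|I\setminus I_0|=1$, so it is the family of minors of a matrix. Hence (E) follows from (H) and (I), exactly as in Section 2.

For (S), let $i\in I_1$ and expand at $p_i$:
$$\sum_g\hbar^{2g-1}\omega_{g,1}=\Big(\frac{n_i}y+\xi_i+O(y)\Big)dy,\qquad \xi_i=\sum_g\hbar^{2g-1}\xi_{i,g}.$$
We claim that
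$$\sum_{I_1}\xi_i=-\sum_{I_2}n_j,\qquad 2\sum_{I_1}n_i\xi_i=\sum_{I_1}n_i^2+\sum_{I_2}n_j^2-\sum_{I_3}n_k^2 . \tag{4}$$

For $g=0$, the fibre sums of $\omega$ and $\omega^2$ have poles only at $0,1,\infty$, of orders at most one and two respectively. They are determined by their leading coefficients at these three points. Expanding at $0$ gives the right sides of (4).

For $g\ge1$, property (a) gives $\sum\xi_{i,g}=0$. The quadratic differential in (b) has at most three simple poles, so it vanishes. Its polar coefficient at $0$ is $2\sum_{i\ne i'}\nu_i\xi_{i',g}=-2\sum\nu_i\xi_{i,g}$. This proves (4).

Let $\xi_i^+$ be the Taylor expansion of $\xi_i$ at $\nu+\hbar(e_j-e_k)$. By (4),
$$\sum(\xi_i^+-\xi_i)=-1,\qquad \sum n_i(\xi_i^+-\xi_i)=n_j+n_k.$$
Therefore
$$\sum_{I_1}(n_i+n_j+n_k)(\xi_i^+-\xi_i)=0 . \tag{5}$$

Now apply (3) to points $a,b,z,w$ with $D=-[b]-[w]$, and expand to first order in $z-w$. This gives
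$$\frac{a-b}{(w-a)(w-b)}+\partial_z\log\frac{\Theta([a]-[b]+[z]-[w])}{\Theta([z]-[w])}\bigg|_{z=w}=\frac{a-b}{(w-a)(w-b)}\,\frac{\Theta([a]-[w])\,\Theta([w]-[b])}{\Theta([a]-[b])}.$$
Take $(w,a,b)=(p_i,p_j,p_k)$. By (c), the left side is $y'(p_i)(\xi_i^+-\xi_i)$. Moreover
$$\epsilon_{ijk}\,e^{Q_{ii}-Q_{ij}-Q_{ik}+Q_{jk}}=\frac{p_k-p_j}{y'(p_i)(p_i-p_j)(p_i-p_k)}. \tag{6}$$
So $\xi_i^+-\xi_i=-\epsilon_{ijk}\,\tau(e_j-e_i)\tau(e_i-e_k)/\tau(e_j-e_k)$, and (5) becomes (S). ∎

Let $\mathcal R=\{e_i-e_j:c(i)\ne c(j)\}$. This symmetric set generates $\Lambda$. Put
$$\Delta_\alpha f(n)=f(n+\alpha)+f(n-\alpha)-2f(n).$$
Feasible lattice polygons are tileable by Thurston's criterion [G, §1.4], so $\varphi=\log Z$ is finite on $U\cap\Lambda$. Summing (E) over $i$ and $b$, for $Z$ and for the leading order of $\tau$, gives
$$\sum_{\alpha\in\mathcal R}e^{\Delta_\alpha\varphi(n)}=2m,\qquad \sum_{\alpha\in\mathcal R}e^{Q(\alpha,\alpha)}=2m. \tag{7}$$
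Identity (E) also gives $\Delta_\alpha\varphi<0$ and $Q(\alpha,\alpha)<0$, because $d\ge2$.

## 4. The leading order

**Lemma 7.** *On closed subcones of $U$, $\varphi(n)=F_0(n)+o(|n|^2)$.*

*Proof.* By the variational principle [CKP], $T^{-2}\varphi(n)$ tends to the entropy $\operatorname{Ent}(\nu)$ of the limit shape whenever $n/T\to\nu$. The entropy density with respect to $dX_1dX_2$ vanishes outside the liquid region. Inside it, by (K3), the density is $\mathcal D(y)/\pi$, where $\mathcal D$ is the Bloch–Wigner dilogarithm. Thus
$$\operatorname{Ent}(\nu)=\frac1\pi\Big|\int_{\operatorname{Im}z>0}\mathcal D(y)\,dX_1\wedge dX_2\Big|>0.$$

The map $X$ extends smoothly to the boundary circle. Indeed, $\eta y(y-1)=(X_1+X_2)y-X_1$ is a real rational function, regular where $y$ is finite, and $X_1+X_2$ is its imaginary part divided by $\operatorname{Im}y$. At the poles of $y$, divide the equation by $y$ first. Comparing residues gives $X_{c(i)}(p_i)=\nu_i$.

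Write $\log y=a_1+\mathrm i\theta_1$ and $\log(1-y)=a_2+\mathrm i\theta_2$, so that $d\mathcal D=a_1d\theta_2-a_2d\theta_1$. Put
$$W=\operatorname{Im}\Phi,\qquad A=\operatorname{Re}\Phi-a_1X_1-a_2X_2,\qquad \lambda=X_1dX_2-X_2dX_1.$$
The definition of $X$ gives
$$dW=X_1d\theta_1+X_2d\theta_2,\qquad dA=-a_1dX_1-a_2dX_2.$$
Since $dW$ is closed, $d\theta_1\wedge\lambda=dW\wedge dX_2$ and $d\theta_2\wedge\lambda=-dW\wedge dX_1$. Hence $d\mathcal D\wedge\lambda=dW\wedge dA$, and
$$2\mathcal D\,dX_1\wedge dX_2=d(\mathcal D\lambda+A\,dW).$$

On the real line, $\mathcal D=0$ and $W$ is constant between the $p_i$. Along a small semicircle over $p_i$, $W$ changes by $-\pi\nu_i$ in the limit, and $A\to(Q\nu)_i$ by (2). Stokes' theorem gives $\operatorname{Ent}=|F_0|$.

So $F_0$ never vanishes, and it has constant sign on $U$. Since $\Delta_\alpha\varphi<0$, the function $\operatorname{Ent}$ is concave along each $\alpha\in\mathcal R$. Since $\partial^2_\alpha F_0=Q(\alpha,\alpha)<0$, the sign is positive. ∎

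## 5. Convergence of second differences

We prove a lattice version of Savin's small perturbation theorem [S] for equation (7). The Lipschitz estimate uses doubling of variables, as in Ishii and Lions [IL].

Call a quadratic polynomial $P$ on $V$ *balanced* if $\sum_{\mathcal R}e^{\partial_\alpha^2P}=2m$. Let $B_R$ be the ball of radius $R$ in $\Lambda$.

**Lemma 8.** *Given $M$, there are $\theta\in(0,1)$ and $\varepsilon_0,R_0,C>0$ with the following property. Let $R\ge R_0$ and $0<\varepsilon\le\varepsilon_0$. Suppose that on $B_R$*
$$\sum_{\mathcal R}e^{\Delta_\alpha f}=2m,\qquad |f-P|\le\varepsilon R^2,$$
*where $P$ is balanced and $\|\nabla^2P\|\le M$. Then some balanced $P'$ satisfies $\|\nabla^2(P'-P)\|\le C\varepsilon$ and $|f-P'|\le\frac\varepsilon2(\theta R)^2$ on $B_{\theta R}$.*

*Proof.* Put $v=f-P$ and $\pi_\alpha=e^{\partial_\alpha^2P}/2m$. Then
$$\pi_\alpha\ge\pi_*(M)>0,\qquad \sum\pi_\alpha=1,\qquad \sum\pi_\alpha e^{\Delta_\alpha v}=1.$$

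*Step 1: a Lipschitz bound.* Let $A=512$ and $L=4A/\pi_*$. Fix $x_0\in B_{R/2}$ and $\alpha\in\mathcal R$. Maximize
$$\Psi(x,s)=v(x+s\alpha)-v(x)-\varepsilon A|x-x_0|^2-\varepsilon Ls(R-s)$$
over lattice points with $|x-x_0|\le R/8$ and integers $0\le s\le R/16$.

Suppose the maximum is positive. Since $|v|\le\varepsilon R^2$, it is attained with $|x-x_0|<R/16$ and $0<s<R/32$. Put $x'=x+s\alpha$. Comparing with $(x\pm\beta,s)$, with $(x,s\pm1)$ and with $(x\pm\alpha,s\mp1)$ gives, respectively,
$$\Delta_\beta v(x')\le\Delta_\beta v(x)+4A\varepsilon,\qquad \Delta_\alpha v(x')\le-2L\varepsilon,\qquad \Delta_\alpha v(x)\ge(2L-4A)\varepsilon\ge0 .$$
The equations at $x'$ and $x$ then imply
$$1\le\pi_\alpha e^{-2L\varepsilon}+e^{4A\varepsilon}\sum_{\beta\ne\alpha}\pi_\beta e^{\Delta_\beta v(x)}\le\pi_\alpha e^{-2L\varepsilon}+(1-\pi_\alpha)e^{4A\varepsilon}.$$
The right side is less than 1 for small $\varepsilon$, a contradiction. So $\Psi(x_0,1)\le0$, which gives $v(x_0+\alpha)-v(x_0)\le L\varepsilon R$.

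*Step 2: compactness.* Suppose the lemma fails along a sequence with $\varepsilon\to0$ and $R\to\infty$, for the constants $\theta,C$ chosen below. By Step 1, along a subsequence $v(Rx)/(\varepsilon R^2)$ converges uniformly on $|x|\le1/3$ to a Lipschitz function $v_\infty$ with $|v_\infty|\le1$. We may assume that the $\pi_\alpha$ converge too.

Let a smooth function $\chi$ touch $v_\infty$ strictly from above at an interior point. At nearby lattice maxima, $\Delta_\alpha v\le\varepsilon(\partial_\alpha^2\chi+o(1))$. The equation then gives $\sum\pi_\alpha\partial_\alpha^2\chi\ge0$. Touching from below gives the opposite inequality.

So $v_\infty$ is a viscosity solution, hence a smooth solution, of the constant-coefficient elliptic equation $\sum\pi_\alpha\partial_\alpha^2v_\infty=0$. Its quadratic Taylor polynomial $P_\infty$ at $0$ solves the same equation. Interior estimates give $\|\nabla^2P_\infty\|\le C_1$ and $|v_\infty-P_\infty|\le C_1|x|^3$ for $|x|\le1/4$, with $C_1=C_1(M)\ge1$.

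Take $\theta=1/(4C_1)$ and $C=C_1+1$. Put
$$P'(x)=P(x)+\varepsilon R^2P_\infty(x/R)+\kappa|x|^2,$$
with $\kappa=O(\varepsilon^2)$ chosen to make $P'$ balanced. Far along the sequence, $P'$ satisfies the conclusion. This is a contradiction. ∎

Fix a large lattice ball $B$ about $0$. Let $[f](n)$ be the restriction of $f(n+\cdot)$ to $B$, modulo affine functions. It lies in a fixed finite-dimensional normed space and records the second differences of $f$ near $n$.

**Proposition 9.** *On closed subcones of $U$, $[\varphi-F_0](n)\to0$ as $|n|\to\infty$.*

*Proof.* Let $P$ be the quadratic Taylor polynomial of $F_0$ at $n$. It is balanced by (7). By Lemma 7, given a small $\varepsilon>0$ there is $\gamma>0$ such that, for all large $n$, we have $|\varphi-P|\le\varepsilon R^2$ on the ball of radius $R=\gamma|n|$ about $n$.

Enlarge $R_0$ so that $B\subset B_{\theta R_0}$, and iterate Lemma 8 until the radius falls below $R_0$. The Hessians change by at most $2C\varepsilon$ in total, so one value of $M$ serves throughout. We obtain $[\varphi-P](n)=O(\varepsilon)$, with a constant independent of $\varepsilon$. Also $[P-F_0](n)=O(1/|n|)$. ∎

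## 6. Rigidity and the proof of Theorem 1

Divide (H), (E) and (S) by $Z_{ik}Z_{jl}$, $Z(n)^2$ and $|n|Z(n)Z(n+e_j-e_k)$ respectively. Replace (I) by its consequence
$$\varphi(n+t+\alpha)-\varphi(n+t)-\varphi(n+\alpha)+\varphi(n)=0,\qquad\alpha\in\mathcal R.$$
For $B$ large enough, the resulting system has the form
$$\mathcal E\big(n/|n|,[\varphi](n)\big)=0$$
with $\mathcal E$ smooth.

Let $F^G=F_0+\dots+F_G$. Proposition 6 and Taylor's theorem, with $\hbar=1/|n|$, give
$$\mathcal E\big(n/|n|,[F^G](n)\big)=O(|n|^{-2G-2}) \tag{8}$$
on closed subcones. Let $\mathcal L_\nu$ be the differential of $\mathcal E(\nu,\cdot)$ at the function $\delta\mapsto Q(\delta,\delta)/2$.

**Lemma 10.** *Let $v:\Lambda\to\mathbb R$ have $[v]$ bounded and $\mathcal L_\nu[v](x)=0$ for all $x$. Then $v$ is affine.*

*Proof.* The linearization of (7) is $\sum_{\mathcal R}e^{Q(\alpha,\alpha)}\Delta_\alpha v=0$. So every second difference of $v$ is a bounded harmonic function for an irreducible random walk on $\Lambda$, and is therefore constant. Hence $v(x)=\frac12\dot Q(x,x)$ plus an affine function. The symmetric matrix $\dot Q_{ij}$ is defined up to adding $c_i+c_j$.

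Work modulo $\varepsilon^2$ and put $Q^\varepsilon=Q+\varepsilon\dot Q$. The function $e^{Q^\varepsilon(\delta,\delta)/2}$ satisfies (I), (H), and (S) with the coefficients $n_i$ replaced by $\nu_i$. We use these three facts in turn.

*Equation (H).* The numbers $e^{Q^\varepsilon_{ij}}$, $i<j$, satisfy the three-term Plücker relations. So they are the minors of a $2\times m$ matrix that deforms the matrix with columns $(1,p_i)$. After adding $c_i+c_j$ to $\dot Q_{ij}$, we have $Q^\varepsilon_{ij}=\log|p^\varepsilon_i-p^\varepsilon_j|$ for $i\neq j$ and some points $p_i^\varepsilon$.

*Equation (I).* The difference $\sum_{j\in I_a}Q^\varepsilon_{ij}-\sum_{j\in I_b}Q^\varepsilon_{ij}$ is independent of $i$. Let $P_a=\prod_{I_a}(z-p_i^\varepsilon)$. It follows that $P_1/P_3$ takes the same value at all points of colour 2. So a multiple $y^\varepsilon$ of $P_1/P_3$ deforms $y$ and satisfies (K1).

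Condition (I) also determines the diagonal of a matrix from its off-diagonal entries. Hence $Q^\varepsilon$ is exactly the matrix associated with $y^\varepsilon$.

*Equation (S).* Drop the superscript $\varepsilon$, and let $h=\sum\nu_i/(z-p_i)$ with $\nu$ undeformed. By (6),
$$\sum_{i\in I_1}\frac{\nu_i+\nu_j+\nu_k}{y'(p_i)(p_i-p_j)(p_i-p_k)}=0\qquad(j\in I_2,\ k\in I_3).$$
Consider the form
$$\Big(h+(\nu_j+\nu_k)\frac{y'}y-\nu_j\frac{y'}{y-1}\Big)\frac{(y-1)\,dz}{y'\,(z-p_j)(z-p_k)}.$$
The first factor is regular at $p_j$ and $p_k$. So the form has poles only at the points of colour 1 and at the points $r$. The residues at the former sum to zero by the previous equation. Therefore
$$\sum_r\frac{h(r)\,(y(r)-1)}{y''(r)\,(r-p_j)(r-p_k)}=0\qquad(j\in I_2,\ k\in I_3).$$

The polynomials $P_2P_3/((z-p_j)(z-p_k))$ span all polynomials of degree at most $2d-2$. There are $2d-2$ distinct points $r$, and $y(r)\ne1$. Thus $h(r)=0$ for all $r$, modulo $\varepsilon^2$.

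By Lemma 5, the deformation is a Möbius change of $z$. So $\dot Q=0$ on $V$. ∎

The last step turns convergence into a full expansion, in the spirit of Máté, Nevai and Zaslavsky [MNZ].

*Proof of Theorem 1.* Put $\psi=\varphi-F^G$ and $u(n)=\|[\psi](n)\|$. By Proposition 9, $u\to0$ on closed subcones. We claim that each closed subcone has constants $L,C$ such that, for large $n$ in it,
$$u(n)\le\tfrac12\max_{|n'-n|\le L}u(n')+C|n|^{-2G-2}. \tag{9}$$

Otherwise there are points $n_k$ with $|n_k|\ge k^2$ that violate (9) with $L=C=k$. We may assume $n_k/|n_k|\to\nu\in U$. The functions $v_k=\psi(n_k+\cdot)/u(n_k)$ satisfy $\|[v_k]\|\le2$ on $B_k$ and $\|[v_k](0)\|=1$. After subtracting affine functions, a subsequence converges pointwise to some $v$ with $[v]$ bounded and $[v](0)\ne0$.

Subtract (8) from the equation for $\varphi$ at $n_k+x$, and divide by $u(n_k)$. The error term becomes $O(1/k)$. Both $[\varphi](n_k+x)$ and $[F^G](n_k+x)$ tend to $Q(\delta,\delta)/2$. The mean value theorem therefore gives $\mathcal L_\nu[v](x)=0$. This contradicts Lemma 10 and proves (9).

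Iterate (9) about $(2G+2)\log_2|n|$ times, inside a slightly larger subcone. We obtain
$$u(n)=O(|n|^{-2G-2}).$$

It remains to sum twice. We may take $K$ convex with nonempty interior. Any two lattice points of $K$ with norms in $[T,4T]$ are joined by a lattice path of length $O(T)$ in a slightly larger subcone, at distance of order $T$ from the origin.

So, for fixed $\alpha\in\Lambda$, the difference $\psi(n+\alpha)-\psi(n)$ has oscillation $O(T^{-2G-1})$ on this shell. Summing over dyadic $T$ gives
$$\psi(n+\alpha)-\psi(n)=\ell(\alpha)+O(|n|^{-2G-1}),$$
and $\ell$ is additive. The same argument applied to $\psi-\ell$ gives $\psi-\ell=c+O(|n|^{-2G})$.

Any two closed subcones lie in a third, and $F_g(n)\to0$ for $g\ge2$. So $\ell$ and $c$ depend on neither $K$ nor $G$. ∎

## 7. Comparison with the wording of Eynard's conjecture

In [E] the tangent lines are $x=u+\tau v$, and $y_E=(1-2v)/(1+2v)$. Put $X_1=x-\tau/2$ and $X_2=\tau$. Then $y=-y_E$ and $\omega=u\,d\log y_E$. Up to sign conventions, our $F_g$ is thus $F_g(\log y_E,u)$ in the notation of [E].

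Conjecture 6.1 is written with $F_g(u,\log y_E)$, which [E] treats as the same number by symplectic invariance. That invariance can fail for curves with logarithms [Ho]. It fails here, so the exchange is necessary.

Take the hexagon of [E, §7.1], with parameters $|a|<1$ and $b>0$:
$$u=\tfrac{a+b}2+\gamma(z+z^{-1}),\qquad v=\tfrac{a(1+b)}2+\gamma(z^{-1}-z),\qquad 16\gamma^2=(1-a^2)\,b\,(b+2).$$
Fix $b=1$ and let $a\to1/2$. The hexagon stays nondegenerate, but a simple zero of $y_E$ approaches each zero $z=\pm1$ of $du$.

In the coordinate $\zeta$ defined by $u-u(\pm1)=\zeta^2/2$, this zero lies at $\varepsilon_\pm\to0$, and $\varepsilon_\pm^2$ is real. Put $\zeta=\varepsilon_\pm w$. The odd part of $\log y_E$ tends to $-\operatorname{artanh}w$, and the regular part of $\omega_{0,2}$ tends to zero. By homogeneity,
$$F_2(u,\log y_E)=(f+o(1))\,(\varepsilon_+^{-4}+\varepsilon_-^{-4}),$$
where $f$ is the invariant $F_2$ of the local curve $(w^2/2,\operatorname{artanh}w)$.

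For a curve $(w^2/2,\ w+\sum_{k\ge2} y_kw^{2k-1})$, $F_2$ is, up to sign, the genus-two Witten–Kontsevich potential at $t_k=-(2k-1)!!\,y_k$ [E2]. Here $(t_2,t_3,t_4)=(-1,-3,-15)$, so
$$\pm f=\frac{t_4}{1152}+\frac{29\,t_2t_3}{5760}+\frac{7\,t_2^3}{1440}=-\frac1{360}.$$
Hence $F_2(u,\log y_E)$ is unbounded as $a\to1/2$. The true coefficient of $T^{-2}$ is analytic there, by Theorem 1 or by MacMahon's formula. The normalizing factors in [E, Theorem 3.1] do not depend on $a$, so they cannot account for the difference.
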